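\documentclass[a4paper,11pt]{amsart}

\usepackage{amsfonts,amssymb}

\theoremstyle{plain}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem*{corC}{Corollary C}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{pro}[thm]{Proposition}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\BB}{\mathcal{B}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\WW}{\mathcal{W}}
\newcommand{\ZZ}{\mathcal{Z}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\df}{def}
\DeclareMathOperator{\sz}{size}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\rk}{rank}

\begin{document}

\title[Small normalizers and centralizers]
{A residually finite periodic group with small normalizers and centralizers}
\author{Claude}
\date{Autonomous unpublished manuscript}

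\begin{abstract}
We construct an infinite $2$-generator residually finite periodic group in which every non-trivial subgroup has finite index in its normalizer, and every non-trivial element has a finite cyclic centralizer.
This answers in the negative a question of Fern\'andez-Alcober, Legarreta, Tortora and Tota about centralizers, and settles the corresponding question about normalizers.
The group is a Tarski monster for the profinite topology: each of its closed subgroups is either finite cyclic or of finite index.
\end{abstract}

\maketitle

\section{Introduction}

How small can the normalizers and the centralizers of a group be?
For a finite $p$-group $G$, Fern\'andez-Alcober, Legarreta, Tortora and Tota \cite{FLTT1} examined the effect of a bound $p^k$ on the indices $|N_G(H):H|$ of the non-normal subgroups, or on the indices $|C_G(x):\langle x\rangle|$ of the non-normal cyclic subgroups.
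If $G$ is non-abelian and $p$ is odd, either bound forces $|G|\le p^{2k+2}$.
In \cite{FLTT2,FLTT3} they went on to infinite groups, where the natural conditions are
\begin{equation}
\label{FNI}
|N_G(H):H|<\infty
\quad
\text{for every $H\not\trianglelefteq G$,}
\end{equation}
and the weaker
\begin{equation}
\label{FCI}
|C_G(x):\langle x\rangle|<\infty
\quad
\text{for every $\langle x\rangle\not\trianglelefteq G$.}
\end{equation}
These define the \emph{FNI-groups} and the \emph{FCI-groups}, respectively.

Among locally finite groups the two conditions are equivalent, and the infinite groups satisfying them are cyclic extensions of Dedekind groups \cite{FLTT2,FLTT3}.
Tarski monsters also satisfy both conditions, so no such description is possible for all periodic groups.
But Tarski monsters have no non-trivial finite quotients, and one may hope that the description survives when finite quotients are plentiful.
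This is true if the indices in (\ref{FCI}) are bounded: by \cite[Theorem 5.3]{FLTT2}, a periodic locally graded group with that property is locally finite.
The unbounded case is left open in \cite{FLTT2}, where it is asked whether a periodic residually finite group must be locally finite if all its non-trivial elements have finite centralizers.
As noted there, the groups of Golod, Grigorchuk and Gupta--Sidki are not counterexamples.

Our first result shows that the answer is negative, even under the stronger condition (\ref{FNI}).

\begin{thmA}
There exists an infinite $2$-generator residually finite periodic group $G$ such that:
\begin{enumerate}
\item[(i)]
$|N_G(H):H|<\infty$ for every subgroup $H\ne 1$.
\item[(ii)]
$C_G(x)$ is finite and cyclic for every element $x\ne 1$.
\end{enumerate}
\end{thmA}

Thus $G$ has no infinite abelian subgroups, and \emph{every} infinite subgroup of $G$, finitely generated or not, is just infinite.

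We obtain (i) from a more precise statement.
Ershov and Jaikin-Zapirain \cite{EJ} constructed infinite finitely generated residually finite $p$-groups whose finitely generated subgroups are all finite or of finite index.
They describe the same problem for arbitrary subgroups as a major open one.
We do not solve that problem, but we solve it for the subgroups that are closed in the profinite topology, with no assumption of finite generation.

\begin{thmB}
Let $Q_0\ne 1$ be a finite $2$-generator group of odd order.
The group $G$ of Theorem A can be chosen to map onto $Q_0$ and to satisfy the following:
\begin{enumerate}
\item[(i)]
If $H$ is a non-cyclic subgroup, then $|G:HN|$ is bounded as $N$ runs over the normal subgroups of finite index.
In particular, every subgroup that is closed in the profinite topology is finite cyclic or of finite index.
\item[(ii)]
For every prime $p$, some normal subgroup of finite index has no elements of order $p$.
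\end{enumerate}
\end{thmB}

Shalev \cite{Sha} proved that a periodic residually finite group is locally finite if some finite $2$-subgroup has finite centralizer.
Nothing of this kind holds for odd orders, even for a coprime action.

\begin{corC}
For every odd $m>1$, there is an infinite finitely generated residually finite periodic group, whose elements have orders coprime to $m$, which admits an automorphism of order $m$ with all non-trivial powers fixed-point-free.
\end{corC}

The group $G$ is a limit of hyperbolic groups, each obtained from the previous one by adding a relation $g^n=1$ with $n$ large.
Osin \cite{Osi2} used such limits to produce periodic groups with positive first $\ell^2$-Betti number, and residually finite examples were given by L\"uck and Osin \cite{LO}.
The closest earlier construction is that of Kionke and Schesler \cite{KS}, whose periodic groups are hereditarily just infinite.
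From them we take the idea of building the finite quotients out of elementary abelian layers, with a new prime for every layer.

The difficulty is to control centralizers and finite quotients at the same time.
Passing to the largest residually finite quotient of the limit may create new commuting pairs.
Wise's theory \cite{Wis} provides residually finite quotients by large powers, but with no control over the parity of $n$, and a single involution is fatal by Shunkov's theorem \cite{Shu}.
Our main tool is Theorem \ref{rigidity}.
Roughly, it says that the hyperbolic groups in our sequence have no proper quotient which agrees with them on a large ball and has the same first $\ell^2$-Betti number.
This is proved in Section 3 by a spectral gap argument.
It leaves so much freedom in the choice of the layers that, in Section 4, we can make them small enough to be covered by prescribed subgroups.

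\vspace{10pt}

\noindent
\textit{Notation.\/}
Throughout, $F$ is the free group on $X=\{x_1,x_2\}$, and quotients of $F$ carry the word metric defined by $X$.
We write $|w|$ for the length of a word or a path, and $|g|_G$ for the length of an element of $G$.
The operator norm is $\|\cdot\|$, and the Hilbert--Schmidt norm is $\|\cdot\|_2$.
A subgroup $E\le G$ is \emph{malnormal} if $E\cap tEt^{-1}=1$ for all $t\in G\smallsetminus E$.
We use the basic properties of hyperbolic groups \cite{CDP} and of von Neumann dimension \cite[Chapter 1]{Luc2}.

\section{Preliminary results}

Let $\Gamma$ be a quotient of $F$.
Its Cayley graph has an edge $(h,x)$ from $h$ to $hx$ for all $h\in\Gamma$ and $x\in X$.
Let $\CC(\Gamma)$ be the real Hilbert space with the edges as an orthonormal basis, and let $\partial\colon\CC(\Gamma)\to\ell^2(\Gamma)$ be the boundary map.
For a path $\alpha$, let $[\alpha]\in\CC(\Gamma)$ be the signed sum of its edges.
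If $\alpha$ starts at $h$ and has label $w$, we write $[w]_h$ for $[\alpha]$, and we put $[w]=[w]_1$.
The operator
\[
J_w\colon \ell^2(\Gamma)\longrightarrow\CC(\Gamma),
\qquad
\delta_h\longmapsto [w]_h,
\]
has norm at most $|w|$.
Both $\partial$ and $J_w$ commute with the left action of $\Gamma$, and are given by matrices over $\Z F$ that do not depend on $\Gamma$.
The von Neumann dimension of a closed invariant subspace $U$ of $\CC(\Gamma)$ is $\dim_\Gamma U=\sum_{x\in X}\|P_U(1,x)\|^2$, where $P_U$ is the orthogonal projection onto $U$.

Now let $G=\langle X\mid R\rangle$ be a finite presentation, and let $\Gamma$ be a quotient of $G$.
Let $\ZZ(\Gamma)$ be the closed span of the vectors $[\alpha]$ with $\alpha$ a closed path, and let $\BB(\Gamma)$ be the closed span of the $[r]_h$ with $r\in R$ and $h\in\Gamma$.
We put
\[
\Delta=\sum_{r\in R}J_rJ_r^*,
\qquad
\df_R(\Gamma)=\dim_\Gamma\bigl(\ZZ(\Gamma)\ominus\BB(\Gamma)\bigr),
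\]
and we denote by $P$ the orthogonal projection onto $\BB(\Gamma)^\perp=\ker\Delta$.
Note that $P[w]_h$ depends only on $h$ and on the value of $w$ in $G$, and that $\df_R(G)=0$.
We call a normal subgroup $N$ of $G$ \emph{rigid} if $K=1$ is the only normal subgroup of $G$ with $K\le N$ and $\df_R(G/K)=0$.
If $R=\emptyset$, then every normal subgroup is rigid.

Suppose that $Q=G/N$ is finite, and let $V(N)=N/[N,N]\otimes\Q$.
The map $z\mapsto P[z]$ identifies $V(N)\otimes\R$ with $\ZZ(Q)\ominus\BB(Q)$ as a $Q$-module.
For a subspace $W$ of $V(N)$, we define
\[
\sz W=\frac{\dim(\Q Q\cdot W)}{|Q|}.
\]
If $S\colon\ell^2(Q)\to\CC(Q)$ commutes with the action of $Q$, then
\begin{equation}
\label{HS}
|Q|\,\|S\delta_1\|^2=\|S\|_2^2\le\|S\|^2\,\rk S.
\end{equation}

The next lemma is the estimate behind L\"uck's approximation theorem \cite{Luc1}.

\begin{lem}
\label{integer}
Let $c\ge 2$ and $\eta>0$.
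If $k$ is large enough in terms of $c$ and $\eta$, then
\[
\|\Pi-(1-A/c)^k\|_2\le\eta\sqrt m
\]
for every positive semidefinite symmetric integer $m\times m$ matrix $A$ of norm at most $c$, where $\Pi$ is the orthogonal projection onto $\ker A$.
\end{lem}

\begin{proof}
The product of the non-zero eigenvalues of $A$ is a positive integer.
So, for $0<\lambda<1$, at most $m\log c/\log(1/\lambda)$ of them are smaller than $\lambda$.
The square of the left-hand side is then at most $m\log c/\log(1/\lambda)+m(1-\lambda/c)^{2k}$, and it suffices to take first $\lambda$ small and then $k$ large.
\end{proof}

\begin{lem}
\label{defect zero}
Let $N_0\ge N_1\ge\cdots$ be normal subgroups of finite index in $G=\langle X\mid R\rangle$, with intersection $K$.
Suppose that, for every $z\in K$, the size of the span of $z$ in $V(N_j)$ tends to $0$.
Then $\df_R(G/K)=0$.
\end{lem}

\begin{proof}
Let $z$ be a word representing an element of $K$, and put $c=2+\sum_{r\in R}|r|^2$.
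By (\ref{HS}) applied to $PJ_z$, the norm of $P[z]$ in $\CC(G/N_j)$ tends to $0$.
Given $\eta>0$, Lemma \ref{integer} and (\ref{HS}) provide $k$ such that $(1-\Delta/c)^k[z]$ is within $\eta$ of $P[z]$ in every finite quotient.
Hence this vector has norm at most $2\eta$ in $\CC(G/N_j)$ for large $j$.
It is supported in a ball of fixed radius, so for large $j$ it has the same norm in $\CC(G/K)$, where that norm is at least $\|P[z]\|$.
Thus $P[z]=0$ in $\CC(G/K)$.
\end{proof}

We say that $G=\langle X\mid g_1^{n_1},\ldots,g_s^{n_s}\rangle$, with $s\ge 0$, is an \emph{odd presentation} if $G$ is hyperbolic, each $g_i$ has odd order $n_i$ in $G$, and the following $2$-complex $\mathcal X$ is contractible: to the Cayley graph of $G$ we attach one disc for every $i$ and every coset $h\langle g_i\rangle$, along the path from $h$ with label $g_i^{n_i}$.

\begin{lem}
\label{structure}
Let $G$ have an odd presentation.
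Then all virtually cyclic subgroups of $G$ are cyclic, and $C_G(x)$ is cyclic and malnormal for every $x\ne 1$.
If $x\ne 1$ has finite order, then it lies in a conjugate of some $\langle g_i\rangle$, and that conjugate is $C_G(x)$.
\end{lem}

\begin{proof}
The action of $G$ on $\mathcal X$ is free away from the centres of the discs, whose stabilizers are the conjugates of the $\langle g_i\rangle$.
By Smith theory \cite[Section VII.10]{Bro}, an element of prime order has a non-empty connected fixed set, which must be a single centre.
So the normalizer of a subgroup of prime order lies in the stabilizer of that centre.
It follows that these stabilizers are malnormal, and the last assertion holds.

In particular, a non-trivial finite subgroup has cyclic Sylow subgroups.
It then has a normal subgroup of prime order, and so is cyclic.
An infinite virtually cyclic subgroup has neither involutions nor non-trivial finite normal subgroups, and so is cyclic too.
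Finally, let $x$ be of infinite order.
Since $G$ is hyperbolic, the commensurator of $\langle x\rangle$ is virtually cyclic.
Hence it is cyclic, malnormal and equal to $C_G(x)$.
\end{proof}

\begin{lem}
\label{filling}
Let $G=\langle X\mid R\rangle$ be an odd presentation, and let $\langle g\rangle$ be an infinite malnormal subgroup of $G$.
Then $\langle X\mid R,\,g^n\rangle$ is an odd presentation for every large odd $n$.
\end{lem}

\begin{proof}
The group $G$ is hyperbolic relative to $\langle g\rangle$.
Let $K$ be the normal closure of $g^n$, with $n$ large.
By the Dehn filling theorem \cite{Osi1}, $G/K$ is hyperbolic and $g$ has order $n$ in it.
By the Cohen--Lyndon theorem for Dehn fillings \cite[Theorem 2.5]{Sun}, $K$ is freely generated by the elements $tg^nt^{-1}$, where $t$ runs over a suitable left transversal of $\langle g\rangle K$ in $G$.
Thus the $g_i$ keep their orders, $K$ acts freely on $\mathcal X$, and $K\backslash\mathcal X$ is homotopy equivalent to a wedge of circles corresponding to this basis.
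The complex of the new presentation is obtained by attaching one disc along each basis element, and so it is contractible.
\end{proof}

\section{Adding a large power}

Let $G=\langle X\mid R\rangle$ be a finite presentation.
A quotient $\Gamma$ of $G$ is \emph{$\eps$-faithful} if no non-trivial element of $G$ of length at most $1/\eps$ becomes trivial in $\Gamma$.
It is \emph{$\eps$-close} if in addition $\df_R(\Gamma)\le\eps$.
A path in the Cayley graph of $\Gamma$ is \emph{taut} if it is either a geodesic, or an isometrically embedded cycle whose label is non-trivial in $G$.
We say that the presentation is \emph{stable} if there is $0<\mu\le 1/2$ such that every $\mu$-close quotient $\Gamma$ satisfies:
\begin{enumerate}
\item[(S1)]
$\langle\Delta\xi,\xi\rangle\ge\mu\|\xi\|^2$ for every $\xi\in\BB(\Gamma)$.
\item[(S2)]
$\|P[\alpha]\|^2\ge\mu|\alpha|$ for every taut path $\alpha$.
\end{enumerate}
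A taut path does not repeat edges, so $\|[\alpha]\|^2=|\alpha|$.
Hence the presentation with $R=\emptyset$ is stable.

In this section, $G$ is a hyperbolic group with a stable presentation, and we always take $\eps\le\mu$.
Our aim is to show that stability survives the addition of a large power, and that it produces rigid subgroups.
If $c=2+\sum_{r\in R}|r|^2$, then (S1) gives
\begin{equation}
\label{approx}
\|P-(1-\Delta/c)^k\|\le(1-\mu/c)^k
\end{equation}
in every $\mu$-close quotient.
The matrix entries of $(1-\Delta/c)^k$ vanish for edges at distance greater than $k\sum_{r\in R}|r|$.
So there are constants $c_0$ and $0<\theta<1$, independent of $\Gamma$, such that
\begin{equation}
\label{decay}
|\langle Pf,f'\rangle|\le c_0\,\theta^{\,d(f,f')}
\quad
\text{for all edges $f$, $f'$.}
\end{equation}

Let $u_1$ and $u_2$ be words of infinite order in $G$ with $\langle u_1\rangle\cap\langle u_2\rangle=1$.
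By a \emph{$(k_0,k_1)$-graph} in $\Gamma$ we mean an oriented graph on a subset of $\Gamma$ with the following properties: every edge $e$ has a colour $i\in\{1,2\}$ and an exponent $k\in[k_0,k_1]$, and goes from a vertex $y$ to $yu_i^k$; and every vertex has at most one incoming and one outgoing edge of each colour.
For such an edge we put $b(e)=P[u_i^k]_y$.
Distances between edges of this graph are measured in its line graph.

\begin{lem}
\label{dominance}
There exists $k_0$ such that $u_1^{k_0}$ and $u_2^{k_0}$ freely generate a free subgroup of $G$, and the following holds.
Given $k_1$ and $r$, if $\eps$ is small enough and $\Gamma$ is $\eps$-close, then every edge $e$ of a $(k_0,k_1)$-graph in $\Gamma$ satisfies
\[
\|b(e)\|^2\ge 1+\sum_{e'}|\langle b(e),b(e')\rangle|,
\]
where $e'$ runs over the edges other than $e$ at distance at most $r$ from $e$.
\end{lem}

\begin{proof}
The four points $u_i^{\pm\infty}$ of the boundary of $G$ are distinct.
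By the local-to-global principle \cite[Chapter 3]{CDP}, there are $k_*$ and $\lambda$ such that every word $u_{i_1}^{a_1}\cdots u_{i_m}^{a_m}$, with alternating indices and all $|a_j|\ge k_*$, labels a $(\lambda,\lambda)$-quasi-geodesic in $G$.
We take $k_0\ge k_*$, which gives the first assertion.

There are at most $2\cdot3^j$ edges $e'$ at distance $j$ from $e$.
For each of them, there is a path of $j+1$ edges without backtracking which begins with $e$ and ends with $e'$, and it spells a word of the above form.
If $j\le r$ and $\eps$ is small, then distances between points of the corresponding path of the Cayley graph are the same in $\Gamma$ as in $G$.
By (\ref{decay}),
\[
|\langle b(e),b(e')\rangle|
\le
\sum_{a,a'\ge0}c_0\,\theta^{(a+a'+(j-1)k_0)/\lambda-\lambda}
=
c_1\theta^{(j-1)k_0/\lambda},
\]
where $c_1$ does not depend on $k_0$, $k_1$ or $r$.
If $3\theta^{k_0/\lambda}\le1/2$, then the sum in the statement is at most $12c_1$.
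On the other hand, a geodesic word for $u_i^k$ in $G$ is also geodesic in $\Gamma$ for small $\eps$.
So (S2) gives $\|b(e)\|^2\ge\mu|u_i^k|_G$, and this exceeds $1+12c_1$ if $k_0$ is large.
\end{proof}

For the rest of the section, we fix a word $g$ such that $E=\langle g\rangle$ is an infinite malnormal subgroup of $G$.
Let $\tau=\lim|g^j|_G/j$, so that $0<\tau\le|g|$ and $|g^j|_G\ge\tau j$ for $j\ge0$.
If $g$ has finite order $n$ in an $\eps$-faithful quotient $\Gamma$, then $n>1/(\eps|g|)$, and so $n$ is large when $\eps$ is small.
We then put
\[
I=\{A\in\ell^2(\Gamma)\mid A(hg)=A(h)\ \text{for all $h\in\Gamma$}\}.
\]
This subspace has von Neumann dimension $1/n$.
The next lemma is where the bound on $\df_R(\Gamma)$ is used.

\begin{lem}
\label{orthogonal}
Let $t\in G\smallsetminus E$ and $0<\eta\le1$.
If $\eps$ is small enough, and $\Gamma$ is an $\eps$-close quotient in which $g$ has finite order $n$, then
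\[
\sum_{h\in\Gamma}|A(h)A(ht)|\le\eta\|A\|^2
\quad
\text{for every $A\in I$.}
\]
\end{lem}

\begin{proof}
Put $u_1=g$, $u_2=tgt^{-1}$ and $\delta=\eta^2/4$.
Let $\Omega$ be the $n$-regular bipartite graph whose vertices are the left cosets of $\langle u_1\rangle$ and of $\langle u_2\rangle$ in $\Gamma$, with an edge joining $h\langle u_1\rangle$ to $h\langle u_2\rangle$ for every $h\in\Gamma$.

\vspace{8pt}

\noindent
\textit{Claim}.
Every non-empty finite subgraph of $\Omega$ has a vertex of degree less than $\delta n$.

\vspace{8pt}

Otherwise there is a non-empty finite set $Y\subseteq\Gamma$ which contains at least $\delta n$ elements of each coset $y\langle u_i\rangle$ with $y\in Y$.
Let $k_0$ be as in Lemma \ref{dominance}, and put $k_1=10k_0/\delta$ and $L=k_1|u_2|$.
Join every $y\in Y$, by an edge of colour $i$, to the $k_0$th element of $Y$ in the sequence $yu_i,yu_i^2,\ldots$
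The exponents of these edges are at least $k_0$, and on each coset they add up to $k_0n$.
So their average is at most $k_0/\delta$, and at most a tenth of them exceed $k_1$.
After deleting these, we have a $(k_0,k_1)$-graph on $Y$ with $m\ge9|Y|/5$ edges.

Let $B\colon\R^m\to\CC(\Gamma)$ send $e$ to $b(e)$, and put $M=B^*B$.
The paths defining the $b(e)$ have length at most $L$.
Altogether they pass at most $2L$ times through any given edge of the Cayley graph, since the colour and the position in the path determine the initial vertex.
Hence $\|M\|\le2L^2$ and $\|M\|_2\le2L^2\sqrt m$.

Let $\partial_Y$ be the boundary matrix of our graph, and let $\Pi$ be the orthogonal projection onto $\ker\partial_Y$.
The image of $B\Pi$ lies in $U=\ZZ(\Gamma)\ominus\BB(\Gamma)$, and the projection of an edge to $U$ has norm at most $\sqrt\eps$.
Thus
\begin{equation}
\label{upper trace}
\tr(M\Pi)=\|B\Pi\|_2^2\le\|P_UB\|_2^2\le mL^2\eps.
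\end{equation}
By Lemma \ref{integer}, there is $r$, depending only on $L$, such that $\Pi_r=(1-\partial_Y^*\partial_Y/8)^r$ satisfies $\|\Pi-\Pi_r\|_2\le\sqrt m/(10L^2)$.
Write $M=M_0+M_1$, where $M_0$ contains the entries for pairs of edges at distance at most $r$, and $M_1$ contains the others.
For small $\eps$, Lemma \ref{dominance} shows that all eigenvalues of $M_0$ are at least $1$.
So $\tr(M_0\Pi)\ge\rk\Pi\ge m-|Y|\ge4m/9$.
Also $\tr(M_1\Pi_r)=0$, since these two symmetric matrices have disjoint supports, and consequently
\[
|\tr(M_1\Pi)|\le\|M\|_2\,\|\Pi-\Pi_r\|_2\le m/5.
\]
Hence $\tr(M\Pi)\ge m/5$.
This contradicts (\ref{upper trace}) for small $\eps$, and proves the claim.

\vspace{8pt}

We may assume that $A$ has finite support.
Define a function $f$ on the vertices of $\Omega$ by $f(h\langle u_1\rangle)=|A(h)|$ and $f(h\langle u_2\rangle)=|A(ht)|$, so that $\|f\|^2=2\|A\|^2/n$.
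By removing vertices of small degree one at a time, we can orient the edges spanned by the support of $f$ so that all out-degrees are less than $\delta n$.
The Cauchy--Schwarz inequality then bounds the sum in the statement by $\sqrt{\delta n}\sqrt n\,\|f\|^2=\eta\|A\|^2$.
\end{proof}

Let $R'=R\cup\{g^n\}$ and $G'=\langle X\mid R'\rangle$.
We use the symbols $\BB'$, $\Delta'$ and $P'$ for this presentation.
A path $\alpha$ in a quotient $\Gamma$ of $G'$ is \emph{admissible} if it is either a geodesic, or an isometrically embedded cycle with these two properties: its label is non-trivial in $G'$, and every closed path in $\Gamma$ of length less than $\min\{|\alpha|,n|g|\}$ has trivial label in $G'$.

\begin{lem}
\label{far}
Let $D>0$.
If $\eps$ is small enough, $\Gamma$ is an $\eps$-faithful quotient of $G$ in which $g$ has finite order $n$, and $\alpha$ is admissible, then every coset $h\langle g\rangle$ of $\Gamma$ has at least $n/10$ elements at distance greater than $D$ from $\alpha$.
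\end{lem}

\begin{proof}
By the stability of quasi-geodesics, there is $C_1$ such that, for all $j\ge0$, every geodesic of $G$ with ends within $D$ of $1$ and $g^j$ stays within $C_1$ of $\{1,g,\ldots,g^j\}$.
Put $C_2=2C_1/\tau$.
For small $\eps$, we have
\begin{equation}
\label{proper}
|g^j|_\Gamma\le2C_1
\ \Longrightarrow\
\text{$j$ is within $C_2$ of a multiple of $n$.}
\end{equation}
Indeed, a word of length at most $2C_1$ which equals $g^j$ in $\Gamma$ commutes with $g$ in $\Gamma$.
Then it commutes with $g$ in $G$, and so it equals $g^i$ in $G$ for some $|i|\le C_2$.

Put $C_3=C_1+C_2|g|+D$, and choose a positive integer $w$ such that
\[
\tau w-2D-2C_3-2\ge0.9\,\tau w,
\qquad
|g^j|_G+2D\le1.1\,\tau j
\quad
\text{for $j\ge w$.}
\]
Let $q=\lfloor n/w\rfloor$.
We take $\eps$ small in terms of $w$, and in particular we assume that $0.8(q-1)w\ge0.78\,n$ and $w\le0.22\,n$.

Suppose that the set $S$ of all $j\in\Z/n\Z$ with $d(hg^j,\alpha)\le D$ has more than $0.9\,n$ elements.
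By averaging over $a\in\Z/n\Z$, we can choose $a$ so that at least $0.8(q-1)$ of the intervals $[a+iw,a+(i+1)w]$, with $0\le i<q-1$, have both ends in $S$.
We call these intervals \emph{good}.
Let $j_1,\ldots,j_s$ be the points $a+iw$, with $0\le i<q$, that lie in $S$, in cyclic order.
They cut $\Z/n\Z$ into intervals with lengths $l_1,\ldots,l_s$, where $w\le l_i\le0.22\,n$.
Choose a vertex $v_i$ of $\alpha$ within $D$ of $hg^{j_i}$, and let $\beta_i$ be a shortest path inside $\alpha$ from $v_i$ to $v_{i+1}$.
Then $\beta_i$ is a geodesic of $\Gamma$, and $|\beta_i|\le1.1\,\tau l_i$.
So the closed path $\beta=\beta_1\cdots\beta_s$ has length at most $1.1\,\tau n$.

If $\beta_i$ comes from a good interval, then it is a side of a quadrilateral of bounded length whose opposite side is labelled $g^w$.
This quadrilateral lifts to $G$.
Hence $|\beta_i|\ge\tau w-2D$, and every vertex of $\beta_i$ is within $C_1$ of some $hg^j$ with $j$ in the interval.
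By (\ref{proper}), a vertex that $\beta_i$ shares with the path of another good interval is within $C_3$ of an end of $\beta_i$.
It follows that $\beta$ passes through at least $0.8(q-1)\cdot0.9\,\tau w>0.7\,\tau n$ different edges.
In view of the length of $\beta$, it passes through some edge exactly once.
Therefore $\alpha$ is a cycle, $\beta$ winds exactly once around it, and $|\alpha|>0.7\,\tau n$.

Now each $\beta_i$ forms a closed path with a shortest word for $g^{l_i}$ in $G$ and two connecting paths of length at most $D$.
This closed path has length at most $2.2\,\tau l_i<0.5\,\tau n$, so its label is trivial in $G'$, since $\alpha$ is admissible.
Thus the label of $\beta$ is conjugate in $G'$ to $g^n=1$.
Then the label of $\alpha$ is trivial in $G'$, which is a contradiction.
\end{proof}

\begin{pro}
\label{estimates}
There exist $\eps_0,\nu>0$ such that, for every $\eps_0$-close quotient $\Gamma$ of $G$ in which $g$ has finite order $n$, we have:
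\begin{enumerate}
\item[(i)]
$\langle\Delta'\xi,\xi\rangle\ge\nu\|\xi\|^2$ for every $\xi\in\BB'(\Gamma)$.
\item[(ii)]
$\|P'[\alpha]\|^2\ge\nu|\alpha|$ for every admissible path $\alpha$.
\end{enumerate}
\end{pro}

\begin{proof}
Put $T=PJ_g$, $\kappa=\mu\tau$ and $\eta=\kappa\sqrt\mu/(40|g|)$.
By (\ref{approx}), we can fix $k$ so that $P_k=(1-\Delta/c)^k$ satisfies $\|P-P_k\|\le\eta/|g|^2$ in all $\mu$-close quotients.
There is a finitely supported function $t\mapsto a_t$ on $G$, independent of $\Gamma$, such that
\[
(J_g^*P_kJ_gA)(h)=\sum_{t\in G}a_tA(ht).
\]
Take for a moment $\Gamma=G$, and let $A$ be the characteristic function of $\{1,g,\ldots,g^{j-1}\}$.
Since $P_k\ge P$, we get from (S2) that
\[
j\sum_{t\in E}a_t+O(1)
=
\langle P_k[g^j],[g^j]\rangle
\ge
\|P[g^j]\|^2
\ge
\kappa j.
\]
Hence $\sum_{t\in E}a_t\ge\kappa$.

Now let $\Gamma$ be as in the statement.
We apply Lemma \ref{orthogonal} to the finitely many $t\notin E$ with $a_t\ne0$.
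If $\eps_0$ is small, then for every $A\in I$ and every subset $Y$ of $\Gamma$ we obtain
\begin{equation}
\label{main inequality}
\langle TA,T(1_YA)\rangle\ge\kappa\|1_YA\|^2-2\eta\|A\|^2.
\end{equation}
In particular, $\|TA\|^2\ge\kappa\|A\|^2/2$, and $T(I)$ is closed.
The vectors $[g^n]_h$ are the images under $J_g$ of the characteristic functions of the cosets $h\langle g\rangle$.
So we have the orthogonal decomposition
\begin{equation}
\label{decomposition}
\BB'(\Gamma)=\BB(\Gamma)\oplus T(I).
\end{equation}

(i)
Write $\xi=\xi_0+TA$ according to (\ref{decomposition}).
Since $J_{g^n}A=nJ_gA$, we have
\[
\frac\kappa2\|A\|^2\le\|TA\|^2
=
\langle\xi-\xi_0,J_gA\rangle
\le
\bigl(\|J_{g^n}^*\xi\|+|g|\,\|\xi_0\|\bigr)\|A\|.
\]
Thus $\|\xi\|$ is at most a constant multiple of $\|\xi_0\|+\|J_{g^n}^*\xi\|$.
On the other hand, $\langle\Delta'\xi,\xi\rangle\ge\mu\|\xi_0\|^2+\|J_{g^n}^*\xi\|^2$ by (S1), and (i) follows.

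(ii)
By (\ref{decomposition}), we have $P[\alpha]=P'[\alpha]+TA$ with $A\in I$.
There is a constant $D$, depending only on $R$, $g$ and $k$, such that $J_g^*P_k[\alpha]$ vanishes on the set $Y$ of all elements at distance greater than $D$ from $\alpha$.
Hence
\[
|\langle P[\alpha],T(1_YA)\rangle|
=
|\langle(P-P_k)[\alpha],J_g(1_YA)\rangle|
\le
\eta\sqrt{|\alpha|}\,\|A\|.
\]
For small $\eps_0$, Lemma \ref{far} gives $\|1_YA\|^2\ge\|A\|^2/10$.
Since $\eta\le\kappa/40$, it follows from (\ref{main inequality}) that
\[
\frac\kappa{20}\|A\|\le|g|\,\|P'[\alpha]\|+\eta\sqrt{|\alpha|}.
\]
An admissible path is taut with respect to $G$, and so (S2) yields
\[
\sqrt{\mu|\alpha|}
\le
\|P'[\alpha]\|+|g|\,\|A\|
\le
\Bigl(1+\frac{20|g|^2}\kappa\Bigr)\|P'[\alpha]\|+\frac12\sqrt{\mu|\alpha|}.
\]
This proves (ii).
\end{proof}

\begin{thm}
\label{rigidity}
Let $G=\langle X\mid R\rangle$ be a stable presentation of a hyperbolic group, and let $\langle g\rangle$ be an infinite malnormal subgroup.
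There exists $\eps>0$ with the following property.
If $G/N$ is $\eps$-faithful and $g$ has finite order $n$ modulo $N$, then the presentation $G'=\langle X\mid R,\,g^n\rangle$ is stable, and the image of $N$ in $G'$ is rigid.
\end{thm}

\begin{proof}
Let $\eps_0$ and $\nu$ be as in Proposition \ref{estimates}, and put $\eps=\eps_0/(2|g|)$.
Then $1/n\le\eps_0/2$, and $G'$ is an $\eps$-faithful quotient of $G$ in which $g$ has order $n$.
If $g$ has order $n$ in a quotient $\Gamma$ of $G'$, then $\BB'(\Gamma)\ominus\BB(\Gamma)$ is the closure of $PJ_g(I)$, and consequently
\begin{equation}
\label{defects}
\df_R(\Gamma)\le\df_{R'}(\Gamma)+1/n.
\end{equation}

Let $\mu'=\min\{\nu,\eps,1/(n|g|)\}$, and let $\Gamma$ be a $\mu'$-close quotient of $G'$.
Then $g$ has order $n$ in $\Gamma$, and every path that is taut with respect to $G'$ is admissible.
By (\ref{defects}), $\Gamma$ is an $\eps_0$-close quotient of $G$.
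Thus Proposition \ref{estimates} gives (S1) and (S2) for $G'$.

Now let $\Gamma=G'/K$, where $K$ lies in the image of $N$ and $\df_{R'}(\Gamma)=0$.
Again $g$ has order $n$ in $\Gamma$, and $\Gamma$ is an $\eps_0$-close quotient of $G$.
If $K\ne1$, let $\alpha$ be a shortest closed path in $\Gamma$ whose label is non-trivial in $G'$.
A shortcut between two vertices of $\alpha$ would split it into two shorter closed paths, both with trivial label in $G'$, which is impossible.
So $\alpha$ is isometrically embedded, and it is admissible.
Then $P'[\alpha]\ne0$ by Proposition \ref{estimates}, whereas $\ZZ(\Gamma)=\BB'(\Gamma)$.
Hence $K=1$.
\end{proof}

\section{Quotients of odd order}

In this section we construct the finite quotients and prove the main theorems.
Let $N$ be a normal subgroup of finite index in $G=\langle X\mid R\rangle$.
For a subgroup $H$, let $U_H(N)$ be the span of the image of $H\cap N$ in $V(N)$.
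We say that $H$ is \emph{visible below $N$} if $H\not\le N$, and there is $\sigma>0$ such that
\begin{equation}
\label{visible}
\sz\bigl((q-1)U_H(M)\bigr)\ge\sigma
\end{equation}
whenever $M\le N$ is a normal subgroup of finite index in $G$ and $1\ne q\in G/M$.

\begin{lem}
\label{visibility}
Let $G$ have a stable odd presentation, and let $H$ be a non-cyclic subgroup.
If $\eps$ is small enough, and $G/N$ is finite and $\eps$-faithful, then $H$ is visible below $N$.
\end{lem}

\begin{proof}
By Lemma \ref{structure}, $H$ is not virtually cyclic.
So it contains elements $u_1$, $u_2$ of infinite order with $\langle u_1\rangle\cap\langle u_2\rangle=1$.
Let $s_i=u_i^{k_0}$, with $k_0$ as in Lemma \ref{dominance}.
For a quotient $\Gamma$ of $G$, we regard $\ell^2(\Gamma)^2$ as the space of $1$-chains of the graph on $\Gamma$ with edges from $y$ to $ys_i$.
If $J=(J_{s_1},J_{s_2})$, then the boundary map of this graph is $\partial J$.
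Let $\Theta$ be the orthogonal projection onto $\ker\partial J$, let $e$ be the edge from $1$ to $s_1$, and put
\[
v_\Gamma=PJ\Theta e.
\]

For $\Gamma=G$, the graph is a union of $4$-regular trees.
It carries a square-summable flow which does not vanish on $e$, and so $\Theta e\ne0$.
Since $G$ is $\eps$-close for all $\eps$, Lemma \ref{dominance} applies with every $r$, and shows that $\|PJ\psi\|\ge\|\psi\|$ for all $\psi$.
Thus $v_G\ne0$.
The stabilizer of $v_G$ is finite, so it lies in a finite cyclic malnormal subgroup.
If we choose $h\in H$ outside that subgroup, then no non-trivial element fixes both $v_G$ and $hv_G$.
Since $\langle qv_G,v_G\rangle\to0$ as $|q|_G\to\infty$, there is $0<\gamma\le\|v_G\|/5$ such that
\[
\max\{\|(q-1)v_G\|,\|(q-1)hv_G\|\}\ge5\gamma
\quad
\text{for $1\ne q\in G$.}
\]

Let $c\ge2$ bound the norms of $\Delta$ and $(\partial J)^*\partial J$ in all quotients, and put
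\[
w_\Gamma=(1-\Delta/c)^k\,J\,\bigl(1-(\partial J)^*\partial J/c\bigr)^ke.
\]
We can fix $k$ so that $\|v_\Gamma-w_\Gamma\|\le\gamma$ both for $\Gamma=G$, by the spectral theorem, and for every finite $\Gamma$, by Lemma \ref{integer} and (\ref{HS}).
The vectors $w_G$ and $hw_G$ are supported in a ball about $1$, say of radius $\rho$.
Let $Q=G/M$ be finite and $\eps$-faithful, with $\eps$ small, and let $1\ne q\in Q$.
If $|q|_Q\le2\rho$, then the norms of $(q-1)w_Q$ and $(q-1)hw_Q$ can be computed in $G$, and one of them is at least $3\gamma$.
Otherwise $w_Q$ and $qw_Q$ have disjoint supports, and $\|(q-1)w_Q\|\ge4\gamma$.
In both cases, one of $(q-1)v_Q$ and $(q-1)hv_Q$ has norm at least $\gamma$.

For $Q$, the cycle $\Theta e$ is supported in the component of $1$, so it is a combination of closed paths labelled by elements of $H\cap M$.
Hence $v_Q$ and $hv_Q$ lie in $U_H(M)\otimes\R$.
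Now (\ref{HS}) gives (\ref{visible}) with $\sigma=\gamma^2/\bigl(4(|s_1|+|s_2|)^2\bigr)$.
Finally, $s_1\notin N$ for small $\eps$.
\end{proof}

Let $\HH$ be a non-empty finite family of subgroups of $G$.
Consider normal subgroups $N^*\le N$ of $G$ such that $G/N$ has finite odd order and $\Lambda=N/N^*$ is free abelian, and write $\Lambda_H$ for the image of $H\cap N$ in $\Lambda$.
We say that $(N,N^*)$ is a \emph{frame} for $\HH$ if, for every $H\in\HH$:
\begin{enumerate}
\item[(F1)]
$H$ is visible below $N$.
\item[(F2)]
No non-trivial element of $G/N$ centralizes $\Lambda_H$.
\end{enumerate}
The frame is \emph{full} if in addition every $\Lambda_H$ has finite index in $\Lambda$.
Observe that $\Lambda_H$ always has rank at least $2$.
Otherwise it would be centralized by the non-trivial group $HN/N$, which normalizes it and has odd order.

\begin{lem}
\label{layer}
Let $(N,N^*)$ be a frame for $\HH$, let $g\in G$, and let $m\ge1$.
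For every large prime $p$, the subgroup $M=N^pN^*$ has the following property.
Given a family $\WW$ of at most $m|G:M|$ subspaces of $V(M)$, each of size at least $1/m$, there is a normal subgroup $M^*\le M$ of $G$, with $M/M^*$ free abelian, such that:
\begin{enumerate}
\item[(i)]
The image of $H\cap M$ has finite index in $M/M^*$ for every $H\in\HH$.
\item[(ii)]
Every member of $\WW$ has non-zero image in $M/M^*\otimes\Q$.
\item[(iii)]
If $g$ has infinite order modulo $N^*$, then $\langle g\rangle\cap M\le M^*$.
\end{enumerate}
\end{lem}

\begin{proof}
Put $Q=G/N$ and $V=V(M)$.
Under the action of $N/M=\Lambda/p\Lambda$, the space $V\otimes\C$ splits into components $V_\chi$, one for each character $\chi$ of $N/M$.
We say that a subspace of $V$ \emph{meets} $\chi$ if its projection to $V_\chi$ is not zero.
Since $V$ is a section of the free $\Q[G/M]$-module of rank $2$, we have $\dim V_\chi\le2|Q|$.
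Also, every character has at most $|Q|$ conjugates.
Hence a subspace $W$ meets a proportion at least
\begin{equation}
\label{proportion}
\frac{\sz W}{2|Q|}
\end{equation}
of all characters.

\vspace{8pt}

\noindent
\textit{Claim 1}.
For $H\in\HH$, the proportion of characters not met by $U_H(M)$ is $O(1/p)$.

\vspace{8pt}

The group $A=N^*/[N^*,N^*]$ is a finitely generated module over the Laurent polynomial ring $\Z\Lambda$.
Let $A_H$ be the submodule generated by the image of $H\cap N^*$.
In the exact sequence
\[
H_2(p\Lambda)\longrightarrow A_{p\Lambda}\longrightarrow M/[M,M]\longrightarrow p\Lambda\longrightarrow0,
\]
the group $N/M$ acts trivially on $H_2(p\Lambda)$ and on $p\Lambda$.
So $V_\chi\cong A\otimes_{\Z\Lambda}\C_\chi$ for $\chi\ne1$.
Suppose that $\chi(h_0)\ne1$ for some $h_0\in H\cap N$; this excludes a proportion $O(1/p)$ of the characters.
For $h\in H\cap M$, the element $h_0hh_0^{-1}h^{-1}$ lies in $H\cap N^*$, and its $\chi$-component is $\chi(h_0)-1$ times that of $h$.
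Thus $U_H(M)$ meets $\chi$ if and only if
\[
\dim A\otimes_{\Z\Lambda}\C_\chi>\dim(A/A_H)\otimes_{\Z\Lambda}\C_\chi.
\]
Both sides are constant outside the zero set of a non-zero Laurent polynomial that does not depend on $p$.
This zero set contains a proportion $O(1/p)$ of the characters of $\Lambda/p\Lambda$.
So the proportion met by $U_H(M)$ is either $O(1/p)$ or $1-O(1/p)$.
The first option is ruled out by (F1) and (\ref{proportion}).

\vspace{8pt}

Let $T$ be a transversal of $N$ in $G$, write $\chi^t(x)=\chi(txt^{-1})$, and put $k=\lceil(\log p)^2\rceil$.
Let $\gamma$ be a generator of $\langle g\rangle\cap N$.

\vspace{8pt}

\noindent
\textit{Claim 2}.
For large $p$, there are characters $\chi_1,\ldots,\chi_k$ such that:
\begin{enumerate}
\item[(a)]
Every $W\in\WW$ meets some $\chi_i$.
\item[(b)]
For $H\in\HH$, the space $U_H(M)$ meets all the $\chi_i^t$ with $t\in T$.
\item[(c)]
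For $H\in\HH$, the restrictions of the $k|Q|$ characters $\chi_i^t$ to $\Lambda_H$ are non-trivial and have different kernels.
\item[(d)]
If $g$ has infinite order modulo $N^*$, then $\chi_i^t(\gamma)\ne1$ for all $i$ and $t$.
\end{enumerate}

\vspace{8pt}

We choose the $\chi_i$ independently and uniformly at random.
By (\ref{proportion}), the probability that (a) fails is at most
\[
m|Q|\,p^{\rk\Lambda}\Bigl(1-\frac1{2m|Q|}\Bigr)^k,
\]
which tends to $0$.
Conditions (b) and (d) fail with probability $O(k/p)$, the former by Claim 1.

For (c), we identify $\chi_i$ with a linear form $f_i\colon\Lambda\to\F_p$.
Given $(i,t)\ne(i',t')$, choose independent $v_1,v_2\in\Lambda_H$.
By (F2), we may assume that $tv_1\ne t'v_1$ if $t\ne t'$.
Then
\[
f_i(tv_1)\,f_{i'}(t'v_2)-f_i(tv_2)\,f_{i'}(t'v_1)
\]
is a non-zero quadratic polynomial over $\Z$ in the coordinates of the forms.
This is clear if $i\ne i'$.
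If $i=i'$ and the polynomial were zero, then $t'v_1$ would be a rational multiple of $tv_1$ by unique factorization, and so equal to $tv_1$, since $|Q|$ is odd.
For large $p$, the polynomial therefore vanishes with probability at most $2/p$.
When it does not vanish, the restrictions of $\chi_i^t$ and $\chi_{i'}^{t'}$ to $\Lambda_H$ are non-trivial and have different kernels.
Hence (c) fails with probability $O(k^2/p)$, and the claim follows.

\vspace{8pt}

Let $\zeta$ be a primitive $p$th root of unity.
The $\Q$-linear maps $\varphi\colon V\to\Q(\zeta)$ with $\varphi(xv)=\chi_i(x)\varphi(v)$ for all $x\in N$ form a vector space over $\Q(\zeta)$, and a subspace meets $\chi_i$ if and only if some such map is non-zero on it.
As the field is infinite, we can choose one of these maps, $\varphi_i$, which is non-zero on all the spaces $tU_H(M)$, and on all members of $\WW$ that meet $\chi_i$.
Define
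\[
\Phi\colon V\longrightarrow\Q(\zeta)^{k|Q|},
\qquad
v\longmapsto\bigl(\varphi_i(tv)\bigr)_{i,t}.
\]
The kernel of $\Phi$ is $G$-invariant.
Let $M^*$ be its preimage in $M$.
Then $M/M^*$ is free abelian, $M/M^*\otimes\Q=\Phi(V)$, and (ii) follows from (a).

The map $\Phi$ commutes with $N$, if $N$ acts on the $(i,t)$ coordinate through $\chi_i^t$.
By (c), these coordinates are simple and pairwise non-isomorphic $\Q[H\cap N]$-modules.
The submodule $\Phi(U_H(M))$ projects non-trivially to each of them, and so it is the whole of $\Q(\zeta)^{k|Q|}$.
This proves (i).
In the situation of (iii), condition (d) shows that $\gamma$ has no non-zero fixed vectors in $\Phi(V)$.
Since $\gamma$ centralizes $\langle g\rangle\cap M$, this subgroup lies in $M^*$.
\end{proof}

By a \emph{stage} we mean a stable odd presentation of a group $G$, together with a non-empty finite family $\HH$ of subgroups and a full frame $(N,N^*)$ for $\HH$ in which $N$ is rigid.

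\begin{pro}
\label{step}
Consider a stage as above, a non-cyclic subgroup $H_0$ of $G$, an element $a\in G$, and $\eps>0$.
Then there are a normal subgroup $M<N$ of $G$ and a new stage, with group $G'$, family $\HH'$ and frame $(N',N'^*)$, such that:
\begin{enumerate}
\item[(i)]
$G'$ is obtained by adding at most one relator to $G$, and $a$ has finite order in $G'$.
\item[(ii)]
$\HH'$ is the image of $\HH\cup\{H_0\}$, and $M$ is the preimage of $N'$ in $G$.
\item[(iii)]
$G/M$ is $\eps$-faithful, and $|N:M|$ is coprime to $|G:N|$.
\item[(iv)]
$HM=HN$ for every $H\in\HH$.
\end{enumerate}
\end{pro}

\begin{proof}
If $a$ has infinite order, let $g$ be a generator of $C_G(a)$, which is cyclic and malnormal by Lemma \ref{structure}.
Otherwise put $g=1$.
Let $\HH^+=\HH\cup\{H_0\}$.
Choose integers $m_j\to\infty$ such that $m_j$ exceeds $|\HH^+|$ plus the number of elements of length at most $j$, and such that (\ref{visible}) holds below $N$ for the members of $\HH$ with $\sigma=1/m_j$.

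Starting from $(N_0,N_0^*)=(N,N^*)$, we construct full frames $(N_j,N_j^*)$ for $\HH$.
At the $j$th step we apply Lemma \ref{layer} with $m=m_j$, to the family $\HH^+$ if $(N_j,N_j^*)$ is a frame for it, and to $\HH$ otherwise.
We take the prime $p$ so large that it does not divide $2|G:N_j|$ or any of the indices $|\Lambda:\Lambda_H|$ with $H\in\HH$, where $\Lambda=N_j/N_j^*$, and that $N_{j+1}=N_j^pN_j^*$ contains no element of $N_j\smallsetminus N_j^*$ of length at most $j$.
For $\WW$ we take those of the following subspaces of $V(N_{j+1})$ that have size at least $1/m_j$: the spaces $(q-1)U_H(N_{j+1})$, with $H\in\HH^+$ and $1\ne q\in G/N_{j+1}$, and the lines spanned by the elements of $N_{j+1}$ of length at most $j$.
The lemma provides $N_{j+1}^*$, and its parts (i) and (ii) show that $(N_{j+1},N_{j+1}^*)$ is a full frame for $\HH$.
By the choice of $p$, we have $HN_{j+1}=HN_j$ for $H\in\HH$.

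Let $K=\bigcap_jN_j$, let $z\in K$, and let $j\ge|z|_G$.
If the span of $z$ in $V(N_{j+1})$ had size at least $1/m_j$, then we would have $z\notin N_{j+1}^*$, and so $z\notin N_{j+2}$.
Hence this size is less than $1/m_j$, and $\df_R(G/K)=0$ by Lemma \ref{defect zero}.
Since $N$ is rigid, we conclude that $K=1$.

By Lemma \ref{visibility}, there is then $j_0$ such that all members of $\HH^+$ are visible below $N_{j_0}$, with a common constant $\sigma$.
Since $1/m_j\le\sigma$ for large $j$, it follows that $(N_j,N_j^*)$ is a frame for $\HH^+$ for all large $j$, and so it is eventually a full one.
If $a$ has finite order, we take $G'=G$ and one of these frames, with $j$ large.

Assume that $a$ has infinite order.
The order of $g$ modulo $N_j$ tends to infinity.
Whenever it increases from $N_{j-1}$ to $N_j$, we have $\langle g\rangle\cap N_{j-1}\not\le N_{j-1}^*$, so $g$ has infinite order modulo $N_{j-1}^*$, and $\langle g\rangle\cap N_j\le N_j^*$ by Lemma \ref{layer}(iii).
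Choose a large $j$ of this kind, put $M=N_j$, and let $n$ be the order of $g$ modulo $M$, which is odd.
By Lemma \ref{filling} and Theorem \ref{rigidity}, $G'=\langle X\mid R,\,g^n\rangle$ is a stable odd presentation, and the image $N'$ of $N_j$ is rigid.
Let $N'^*$ be the image of $N_j^*$.
Since $g^n\in N_j^*$, we have $G'/N'^*=G/N_j^*$, and only (\ref{visible}) remains to be checked.

Let $L\le N_j$ be a normal subgroup of finite index in $G$ that contains $g^n$.
Passing from $G$ to $G'$ replaces $V(L)$ with its quotient by the submodule generated by $g^n$.
This generator is fixed by $g$, which has order $n$ modulo $L$, so the submodule has size at most $1/n$.
Thus (\ref{visible}) holds in $G'$ with the constant $\sigma-1/n$, which is positive for large $j$.
\end{proof}

\begin{proof}[Proof of Theorems A and B]
We start with the free group $F$, the family $\{F\}$, and the pair $(N,[N,N])$, where $F/N\cong Q_0$.
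For every normal subgroup $M$ of finite index in $F$, the module $V(M)$ is the cycle space of the Cayley graph of $F/M$, which is the sum of a regular and a trivial module.
This gives (F2), and also (F1) with $\sigma=1/2$.
So we have a stage, with group $G_0=F$.

Let $(a_i,b_i)$, for $i\ge0$, be a list of all pairs of elements of $F$.
We pass from $G_i$ to $G_{i+1}$ by Proposition \ref{step}, with $a=a_i$ and $\eps=1/(i+1)$.
For $H_0$ we take $\langle a_i,b_i\rangle$ if this subgroup of $G_i$ is not cyclic, and $G_i$ otherwise; note that $G_i$ is not cyclic, as $\rk\Lambda\ge2$.
Let $K_i$ be the kernel of $F\to G_i$, and let $M_i$ be the preimage in $F$ of the first term of the $i$th frame.
The $K_i$ increase, the $M_i$ decrease strictly, and $K_i\le M_i$.
Put
\[
K=\bigcup_iK_i,
\qquad
G=F/K,
\qquad
N_i=M_i/K.
\]
Then $G$ is infinite and periodic, and it maps onto $Q_0$.
A word of length at most $i$ which is not in $K$ is not in $M_{i+1}$.
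Hence $\bigcap_iN_i=1$, and $G$ is residually finite.

Let $x\in F\smallsetminus K$.
In some $G_i$, the element $x$ has finite order, and so it lies in a conjugate $E$ of one of the finite cyclic subgroups defined by the relators.
By Lemma \ref{structure}, the image of $E$ is the centralizer of $x$ in $G_j$ for all $j\ge i$.
Two elements that commute in $G$ already commute in some $G_j$.
So $C_G(x)$ is the image of $E$, which proves (ii) of Theorem A.

If a prime $p$ divides $|G:N_i|$, then it does not divide $|N_i:N_j|$ for any $j>i$, and so $N_i$ has no elements of order $p$.
If $p$ divides none of the indices $|G:N_i|$, then $G$ has no such elements.
Thus we have
\begin{equation}
\label{primes}
\text{for every prime $p$, almost all $N_j$ have no elements of order $p$,}
\end{equation}
which gives (ii) of Theorem B.
Since $G$ is periodic, (\ref{primes}) also implies that every normal subgroup of finite index contains some $N_j$.

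Let $H$ be a non-cyclic subgroup of $G$.
Then $H$ is not abelian, because centralizers are cyclic.
So it contains the images of a pair $a_i$, $b_i$ that do not commute, and $\langle a_i,b_i\rangle$ belongs to the family of every stage from $G_{i+1}$ on.
By Proposition \ref{step}(iv),
\begin{equation}
\label{dense}
N_{i+1}\le HN_j
\quad
\text{for every $j>i$.}
\end{equation}
Hence $|G:HN|\le|G:N_{i+1}|$ for every normal subgroup $N$ of finite index, and the closure of $H$ contains $N_{i+1}$.
This is (i) of Theorem B.

Now put $L=N_G(H)\cap N_{i+1}$ and $H_1=H\cap N_{i+1}$.
By (\ref{dense}) and Dedekind's law, $L=H_1(L\cap N_j)$ for every $j>i$.
So $L/H_1$ is a quotient of each of the periodic groups $L\cap N_j$, and by (\ref{primes}) it has no elements of prime order.
Therefore $L=H_1$, and
\[
|N_G(H):H|\le|N_G(H):L|\le|G:N_{i+1}|<\infty.
\]
Finally, if $H\ne1$ is cyclic, then $H$ and $C_G(H)$ are finite, and so is $N_G(H)$.
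This proves (i) of Theorem A.
\end{proof}

\begin{proof}[Proof of Corollary C]
Apply Theorem B with $Q_0$ cyclic of order $m$.
Then $G$ has an element $x$ of order $m$.
Since centralizers are abelian, all non-trivial powers of $x$ have the same centralizer $C$, which is finite.
Choose a normal subgroup $N$ of finite index whose elements have orders coprime to $|C|$.
Then $N$, with the automorphism induced by $x$, has the required properties.
\end{proof}

\end{document}
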